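# Local Diffusion Rounding for Sublogarithmic Approximation of Unique Games

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomized $O(\log^{2/3} n)$-approximation algorithm for minimizing the weight of violated constraints in a unique game on $n$ vertices. The algorithm runs in quasi-polynomial time, and its ratio does not depend on the alphabet size $q$. The best published ratios are $O(\log n)$, due to Gupta and Talwar, and $O(\sqrt{\log n\log q})$, due to Chlamtáč, Makarychev and Makarychev. Both are logarithmic once $q$ is polynomial in $n$. Because our ratio is independent of $q$, it extends to equations $x_v=x_u\gamma_{uv}$ over an arbitrary group, finite or infinite.

The main tool is a local diffusion that runs inside a solution of the Sherali–Adams hierarchy. Such a solution describes a random partition that can be inspected at only polylogarithmically many points. We show that every point can nevertheless sample a member of its own class, with a law that varies across the edges by only a constant times the probability of being separated.

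## 1. Introduction

A *unique game* consists of a graph $G=(V,E)$ on $n$ vertices, positive integer edge weights $c_e$, an alphabet $\Sigma$ of size $q$, and a matching $M_e\subseteq\Sigma\times\Sigma$ for every edge $e=(u,v)$. We allow the matchings to be partial. A labeling $\ell:V\to\Sigma$ satisfies $e$ if $(\ell(u),\ell(v))\in M_e$. Its cost is the total weight of the edges it violates, and $\mathrm{OPT}$ denotes the minimum cost. Khot's conjecture [19] implies that no constant approximation ratio is possible in polynomial time, so the question is how the ratio must grow with $n$.

Two answers were given in 2006. Gupta and Talwar [15] obtained the ratio $O(\log n)$ from a linear program. Chlamtáč, Makarychev and Makarychev [11] obtained $O(\sqrt{\log n\log q})$ from a semidefinite program, building on Arora, Rao and Vazirani [3]. For $q=n^{\Omega(1)}$ the second bound gives nothing beyond the first. We show that the exponent of the logarithm can be lowered for every alphabet.

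**Theorem 1.1.** *There is a randomized algorithm that, given a unique game, outputs a labeling of expected cost $O(\log^{2/3}n)\cdot\mathrm{OPT}$. Its expected running time is $N^{O(\log^4N)}$ times a polynomial in the input length, where $N=nq$.*

The ratio improves on both earlier ones whenever $\log q=\omega(\log^{1/3}n)$. It also applies to alphabets that are too large to list. In the *group feedback edge set* problem, every edge $e=(u,v)$ carries an element $\gamma_e$ of a group $\Gamma$. A labeling $\ell:V\to\Gamma$ satisfies $e$ if $\ell(v)=\ell(u)\gamma_e$. One example is to delete a minimum-weight set of equations $x_v-x_u=b_{uv}$ so that the rest are solvable over the integers.

**Theorem 1.2.** *Let $\Gamma$ be any group, given by oracles for multiplication, inversion and equality. Group feedback edge set over $\Gamma$ has a randomized $O(\log^{2/3}n)$-approximation algorithm that runs in quasi-polynomial time.*

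The results have two limitations. The algorithms of [11, 15] run in polynomial time, and ours does not. We also do not reach the ratio $O(\sqrt{\log n})$ that is known for $q=2$ [1].

**Diffusion without a quadratic loss in the cut.** Our starting point is the comparison of flows and diffusions by Henzinger, Rao and Wang [16]. Diffusions are linear and naturally local, but the cuts they find are quadratically worse than those they can certify. In the contraction framework of Kawarabayashi and Thorup [18], the authors of [16] avoid this loss by switching to a local flow. Their connectivity problems have since been solved in linear time for undirected graphs [14] and in almost-linear time for directed graphs [13]. We pursue the underlying question of how good a cut a local method can find.

We keep the diffusion, but run it inside the classes of a relaxed solution. An edge that the solution cuts acts as a reflecting wall and is charged once. All other edges are smoothed out by running the diffusion for longer. A contraction step ensures that these other edges weigh only $O(\log N)$ times as much as the cut edges. The quadratic loss therefore affects the number of steps, which is $O(\log^3N)$, and not the quality of the cut.

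To see how this helps, think of the relaxation as a random partition of the pairs (vertex, label), in which no class contains two labels of one vertex. Let $J(z,w)$ be the probability that $z$ and $w$ share a class. Take the common refinement of $m$ independent copies, and let each $z$ choose a member $w$ of its refined class. The cut grows by a factor of at most $m$, while $w$ is chosen with probability at most $J(z,w)^m$. For $m\approx\log n/\log K$, almost every choice has $J(z,w)>1/K$, and fewer than $K$ labels of any vertex stand in this relation to a given $w$. The rounding of [11] then applies as if the alphabet had size $K$. The total loss is
$$O\Big(\frac{\log n}{\log K}+\sqrt{\log(nK)\log K}\Big),$$
and we take $\log K\approx\log^{1/3}n$.

The difficulty is that the relaxation provides no global partition, so a point cannot list its class and pick a member. The diffusion makes the choice using only local information.

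**Other previous work.** Trevisan [22] gave an early algorithm with a guarantee depending on $n$. For games of value $1-\varepsilon$, Charikar, Makarychev and Makarychev [10] violate a fraction $O(\sqrt{\varepsilon\log q})$ of the constraints. Arora, Barak and Steurer [2] violate a fraction $\varepsilon^{\Omega(1)}$ in subexponential time, using random walks to find small sets of low expansion.

Several of our ingredients are known. We use the hierarchical decompositions of Fakcharoenphol, Rao and Talwar [12], with a depth reduction similar to that of [4]. We use correlated sampling as in Broder [8] and Kleinberg and Tardos [20]. Bounding the gradient of a random walk by its entropy goes back to the theory of walks on groups [17], and was developed for stationary random environments in [7]. The new step is to carry out such an argument when the environment exists only locally, and to combine it with the refinement above.

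**Organization.** Section 2 fixes notation and states the results we cite. Section 3 presents the diffusion and its analysis. Section 4 describes the relaxation and reduces its rounding to an inner procedure, which is given in Section 5. Section 6 treats arbitrary groups. Section 7 bounds the running time and completes both proofs.

## 2. Preliminaries and notations

Logarithms are to base 2 unless written $\ln$. We assume $n,q\ge2$ and that $G$ has no loops. Let $X$ be a finite set with nonnegative weights $c$ on its unordered pairs. Pairs of positive weight are called edges. We write $c(\partial B)$ for the weight of the edges with exactly one end in $B$. For a symmetric function $f$ we put
$$c[f]=\sum_{\{z,z'\}}c(z,z')f(z,z').$$

We use three published results.

**Fact 2.1** ([12]). *Given a pseudometric $\rho$ and weights $c$ on a set $X$ of at most $N$ points, one can compute in polynomial time a hierarchical partition of $X$, with root block $X$ and singletons as leaves, such that*
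$$\sum_{B\text{ not the root}}c(\partial B)\cdot\operatorname{diam}_\rho(\text{parent of }B)\le\Lambda\, c[\rho],\qquad \Lambda=O(\log N).$$

Points at distance zero are treated as one point and are split only at the bottom of the hierarchy, at no cost.

**Fact 2.2** ([6, 9]). *Given an $n$-vertex graph with edge lengths $d_e\ge0$ and a radius $R>0$, one can sample in polynomial time a partition of the vertices with the following properties. Every part lies within distance $R$ of some vertex, called its center. Every edge $e$ is cut with probability $O(\log n)\,d_e/R$.*

**Fact 2.3** (orthogonal separators [11]; see also [5]). *Let $s,k\ge2$. Let $P$ be a collection of at most $s$ unit vectors with nonnegative inner products, whose squared distances satisfy the triangle inequality. For some $\beta\ge1/\mathrm{poly}(s,k)$, one can sample in polynomial time a set $A\subseteq P$ such that:*

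1. *$\Pr[z\in A]=\beta$ for every $z$;*
2. *$\Pr[z,z'\in A]\le\beta/k$ whenever $z$ and $z'$ are orthogonal;*
3. *$A$ contains exactly one of $z,z'$ with probability at most $\beta\cdot O(\sqrt{\log s\log k})\,\|z-z'\|^2$.*

The next definition captures the access that a relaxation gives to a random partition.

**Definition 2.4.** An *$r$-local partition* of $X$, for $r\ge3$, assigns to every $A\subseteq X$ with $|A|\le r$ a distribution $\mu_A$ on partitions of $A$. These distributions must be consistent under restriction. We write $z\sim z'$ when two points lie in one class, and put
$$J(z,z')=\Pr[z\sim z'],\qquad \rho=1-J.$$

The distributions on triples show that $\rho$ is a pseudometric.

A *procedure* is a randomized algorithm that adaptively queries at most $r$ points and sees the partition of the points queried so far. We run it against a local partition as follows. When $z$ is added to the queried set $A$, the partition of $A\cup\{z\}$ is drawn from $\mu_{A\cup\{z\}}$, conditioned on the current partition of $A$. This defines an ordinary probability space.

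**Observation 2.5.** *The output distribution of a procedure does not change if further queries are made before, during or after it, provided that the procedure ignores them and at most $r$ points are queried in total.*

*Proof.* Fix all coins. A run ends in a state $(A,\sigma)$ consisting of the queried set and its partition. The conditional probabilities along the run telescope, so this state has probability $\mu_A(\sigma)$.

Fix an end state $(A,\sigma)$ of the original procedure. It corresponds to those end states $(A',\sigma')$ of the extended procedure with $A'\supseteq A$ and $\sigma'|_A=\sigma$. If $\mu_A(\sigma)=0$, they all have probability zero. Otherwise, query $A$ first, condition on $\sigma$, and then run the extended procedure. It ends in exactly these states, with probabilities $\mu_{A'}(\sigma')/\mu_A(\sigma)$. Hence the numbers $\mu_{A'}(\sigma')$ sum to $\mu_A(\sigma)$. ∎

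In particular, several procedures can be run on one common sample and compared outcome by outcome, as long as together they query at most $r$ points.

## 3. Diffusion algorithm

Throughout this section $|X|\le N$, and
$$h=1+\lfloor\log N\rfloor,\qquad T=\lceil2\Lambda^2\ln N\rceil,\qquad r=20hT=O(\log^4N).\tag{1}$$

**Theorem 3.1.** *Given an $r$-local partition of $X$ and weights $c$, one can compute, with $N^{O(r)}$ operations, probability distributions $p_z$ on $X$, one for each $z\in X$, such that:*

1. *$p_z(w)\le J(z,w)$ for all $z,w$;*
2. *$\sum_{\{z,z'\}}c(z,z')\,\|p_z-p_{z'}\|_1\le3\,c[\rho]$.*

For a global random partition, one could let $p_z$ be the law of a uniform member of the class of $z$. We replace this uniform member by the endpoint of a short walk.

### 3.1. The contraction step

We first build a shallow tree whose nodes are the points of $X$. Every point counts as its own ancestor and its own descendant.

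**Lemma 3.2.** *One can compute a rooted tree on $X$ in which every point has at most $h$ ancestors, and which has the following property. If $B_y$ is the set of descendants of $y$ and $W(y)=c(\partial B_y)$, then*
$$\sum_{y\text{ not the root}}W(y)\,\rho(y,\operatorname{par}(y))\le\Lambda\,c[\rho].$$

*Proof.* Take the hierarchy of Fact 2.1, and call one largest child of each non-leaf block *heavy*. The *center* of a block is the point reached from it by following heavy children. Let $B_y$ be the topmost block with center $y$. If $B_y$ has a parent block $A$, let $\operatorname{par}(y)$ be the center of $A$.

The set $B_y\setminus\{y\}$ is partitioned by the non-heavy blocks hanging off the heavy path from $B_y$ to $y$. These are the blocks $B_z$ with $\operatorname{par}(z)=y$. By induction, $B_y$ is the set of descendants of $y$.

Since $B_y$ is not the heavy child of $A$, we have $|B_{\operatorname{par}(y)}|\ge|A|\ge2|B_y|$. This bounds the number of ancestors. Both $y$ and $\operatorname{par}(y)$ lie in $A$, so the inequality follows from Fact 2.1. ∎

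Define $\operatorname{rep}(z)$ to be the highest ancestor of $z$ that lies in the class of $z$. It can be found with at most $h$ queries. Call $y$ *active* if $\operatorname{rep}(y)=y$. Every point of the form $\operatorname{rep}(z)$ is active. We think of $z$ as being contracted into $\operatorname{rep}(z)$.

An active point other than the root is separated from its parent, and the root has $W=0$. Therefore
$$M:=\sum_yW(y)\Pr[y\text{ is active}]\le\Lambda\,c[\rho].\tag{2}$$

Call an edge $\{z,z'\}$ *live* if $z\sim z'$ and $\operatorname{rep}(z)\ne\operatorname{rep}(z')$. The live edges are those that are neither cut nor contracted.

**Observation 3.3.** *Suppose $z\sim z'$ and $\operatorname{rep}(z)=y$. Then the edge $\{z,z'\}$ is live if and only if $z'\notin B_y$.*

*Proof.* If $z'\notin B_y$, then $y$ is not an ancestor of $z'$, so $\operatorname{rep}(z')\ne y$. If $z'\in B_y$, then $y$ is an ancestor of $z'$ in its class, and no higher ancestor lies in that class. So $\operatorname{rep}(z')=y$. ∎

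### 3.2. The walk

By Observation 3.3, all live edges at an active point $y$ belong to the fixed set $\partial B_y$. We can therefore sample them by rejection.

> **Algorithm 1: one step from an active point $y$.**
>
> 1. Choose an oriented edge $(z,z')$ with $z\in B_y$ and $z'\notin B_y$, with probability $c(z,z')/W(y)$.
> 2. Query the ancestors of $z$ and $z'$. The step is *open* if $\operatorname{rep}(z)=y$ and $z\sim z'$.
> 3. Toss a fair coin $b\in\{0,1\}$. If the step is open and $b=1$, move to $\operatorname{rep}(z')$. Otherwise stay at $y$.
>
> If $W(y)=0$, no edge is chosen and the step is not open.

A step queries at most $2h$ points. Let $Y_s(z)$ be the position after $s$ steps started at $\operatorname{rep}(z)$, and define
$$p^s_z(w)=\Pr[Y_s(z)=w],\qquad p_z=\frac1T\sum_{s=0}^{T-1}p^s_z .$$

### 3.3. Analysis of the walk

For an edge $\{z,z'\}$ and $s<T$, put
$$D_s(z,z')=\sum_w\Big|\Pr[\{z,z'\}\text{ live},\,Y_s(z)=w]-\Pr[\{z,z'\}\text{ live},\,Y_s(z')=w]\Big|.$$

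Run the walks from $z$ and $z'$ on one sample and with the same coins. If $\operatorname{rep}(z)=\operatorname{rep}(z')$, the two walks coincide. Otherwise either $z\not\sim z'$ or the edge is live. Hence
$$\|p^s_z-p^s_{z'}\|_1\le2\rho(z,z')+D_s(z,z').\tag{3}$$

It remains to bound the terms $D_s$. If $M=0$, then by Observation 3.3 no edge is live with positive probability, and all these terms vanish. So assume $M>0$.

Consider the following *stationary experiment*. Choose $y_0$ with probability proportional to $W(y_0)$, query its ancestors, and condition on $y_0$ being active. Then take $T$ steps, visiting $y_1,\dots,y_T$. The next lemma says that the position of the walk, together with the partition around it, is stationary.

**Lemma 3.4.** *Let $\Phi(y)$ be a procedure with real output that queries at most $2h(T+1)$ points. If $\Phi$ is run at $y_t$ after the first $t\le T$ steps of the stationary experiment, then*
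$$\mathbb E[\Phi(y_t)]=\frac1M\sum_yW(y)\,\mathbb E\big[\mathbf 1[y\text{ active}]\,\Phi(y)\big].$$

*Proof.* For $t=0$ this is the definition of the experiment. For a procedure $\Psi$, let $P\Psi$ be the procedure that takes one step and then runs $\Psi$. It suffices to show that the right-hand side has the same value for $P\Psi$ as for $\Psi$, whenever $\Psi=P^j\Phi$ with $j<T$.

Condition on the edge and the coin chosen in the additional step. By Observation 3.3,
$$W(y)\,\mathbb E\big[\mathbf 1[y\text{ active}]\,(P\Psi(y)-\Psi(y))\big]
=\frac12\sum_{(z,z')}c(z,z')\,\mathbb E\Big[\mathbf 1[\{z,z'\}\text{ live},\ \operatorname{rep}(z)=y]\,\big(\Psi(\operatorname{rep}z')-\Psi(\operatorname{rep}z)\big)\Big],$$
where the sum is over all oriented edges. Each comparison here queries at most $8h(T+1)+3h\le r$ points, so Observation 2.5 applies.

Summing over $y$ removes the condition $\operatorname{rep}(z)=y$. The two orientations of each edge then cancel. ∎

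**Lemma 3.5.** $\displaystyle\sum_{s=0}^{T-1}c[D_s]\le M\sqrt{2T\ln N}$.

*Proof.* In step $t$ of the stationary experiment, let $E_t$ be the chosen oriented edge, $O_t$ the event that the step is open, and $b_t$ the coin.

Fix an oriented edge $(z^0,z^1)$, a bit $b$ and a point $w$. Let $\Phi(y)$ take $T-t+1$ steps from $y$. It outputs 1 if its first step chooses $(z^0,z^1)$, is open and has coin $b$, and its last position is $w$. Otherwise it outputs 0.

Apply Lemma 3.4 at time $t-1$. The factor $W(y)$ cancels against the denominator in the probability of choosing the edge. Summing over $y$ with Observation 3.3 gives
$$\Pr[E_t=(z^0,z^1),\ O_t,\ b_t=b,\ y_T=w]=\frac{c(z^0,z^1)}{2M}\,\Pr\big[\{z^0,z^1\}\text{ live},\ Y_{T-t}(z^b)=w\big].$$
Subtract the cases $b=0$ and $b=1$, take absolute values, and sum over $w$ and over oriented edges $f$. We obtain
$$\frac{c[D_{T-t}]}M=\sum_{f,w}\Big|\Pr[E_t=f,O_t,b_t=0,y_T=w]-\Pr[E_t=f,O_t,b_t=1,y_T=w]\Big|.\tag{4}$$

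The rest of the proof takes place in the single probability space of the experiment. Let $F_t$ be its whole transcript just before $b_t$ is tossed. This transcript determines $E_t$ and $O_t$, and the coin $b_t$ is fair and independent of it. By the triangle inequality, the right-hand side of (4) is at most
$$\mathbb E\,\big|\Pr[b_t=0\mid F_t,y_T]-\Pr[b_t=1\mid F_t,y_T]\big|.$$
By the inequalities of Pinsker and Jensen, this is at most $\sqrt{2I_t}$, where $I_t=I(b_t;y_T\mid F_t)$ is mutual information measured in nats.

Since $F_{t+1}$ contains both $F_t$ and $b_t$, the chain rule gives $\sum_{t=1}^TI_t\le H(y_T)\le\ln N$. The lemma follows by the Cauchy–Schwarz inequality. ∎

*Proof of Theorem 3.1.* Run the walk from $z$, and also query $w$. The walk never leaves the class of $z$, so $Y_s(z)=w$ implies $z\sim w$. This proves the first property.

For the second property, average (3) over $s$, and use Lemma 3.5 together with (2) and (1):
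$$\sum_{\{z,z'\}}c(z,z')\|p_z-p_{z'}\|_1\le2c[\rho]+M\sqrt{\frac{2\ln N}T}\le3c[\rho].$$

The distributions are computed by enumerating the $N^{O(r)}$ possible transcripts of the walk. ∎

## 4. The rounding framework

Let $N=nq$, and let $r$ be as in (1). We use the Sherali–Adams relaxation [21] with one semidefinite constraint.

For every $U\subseteq V$ with $|U|\le r$, the relaxation has a distribution $\nu_U$ on labelings of $U$. These distributions are consistent under restriction. Identify $z=(u,a)\in V\times\Sigma$ with the event $\ell(u)=a$, and write $x_z=\Pr[z]$ and $x_{zz'}=\Pr[z\text{ and }z']$. We require the matrix
$$\begin{pmatrix}1&x^{\mathsf T}\\ x&(x_{zz'})\end{pmatrix}\tag{5}$$
to be positive semidefinite. The objective is to minimize
$$\mathrm{val}=\sum_ec_e\Pr[e\text{ is violated}].$$
Every labeling gives a feasible solution, so the minimum is at most $\mathrm{OPT}$.

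### 4.1. Construction of the local partition

Let $X=\{z:x_z>0\}$. The *cloud* $X_u$ consists of the points of $X$ whose first coordinate is $u$.

Given $A\subseteq X$ with $|A|\le r$, let $U$ be the set of vertices that occur in $A$. Draw an infinite sequence of independent labelings from $\nu_U$. Put two points of $A$ in the same class if they first hold in the same labeling of the sequence. This defines an $r$-local partition of $X$ with
$$J(z,z')=\frac{x_{zz'}}{x_z+x_{z'}-x_{zz'}}.$$

We also define weights $\hat c$ on $X$. For every edge $e=(u,v)$ and every $(a,b)\in M_e$, add $c_e\min(x_{(u,a)},x_{(v,b)})$ to the weight of the pair $\{(u,a),(v,b)\}$.

**Lemma 4.1.** *The following hold.*

1. *$\sum_{z\in X_u}J(z,w)\le1$ for every $u\in V$ and $w\in X$.*
2. *$J$ is the Gram matrix of a collection of unit vectors. Distinct points of one cloud have orthogonal vectors.*
3. *$\hat c[\rho]\le2\,\mathrm{val}$.*

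*Proof.* For (1), note that $J(z,w)\le x_{zw}/x_w$ and $\sum_{z\in X_u}x_{zw}=x_w$.

For (2), let $v_\emptyset$ and $v_z$ be vectors with Gram matrix (5). The numbers $\bar x_{zz'}=1-x_z-x_{z'}+x_{zz'}$ lie in $[0,1)$ and form the Gram matrix of the vectors $v_\emptyset-v_z$. We have
$$J(z,z')=\sum_{j\ge0}x_{zz'}\,\bar x_{zz'}^{\,j},$$
so $J$ is positive semidefinite by the Schur product theorem. Its diagonal entries equal 1. For distinct points of one cloud, $x_{zz'}=0$.

For (3), fix $e=(u,v)$. For a pair $z,z'$ matched by $M_e$, let $\delta(z,z')$ be the probability that exactly one of them holds. Then
$$\sum_{z,z'\text{ matched}}\delta(z,z')+\sum_{z\text{ unmatched}}x_z=2\Pr[e\text{ is violated}],\tag{6}$$
where the second sum is over the labels of $u$ and of $v$ that have no partner in $M_e$. Indeed, a satisfying labeling contributes nothing to the left side, while in a violating labeling each of the two chosen labels contributes once.

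Finally, for $z,z'\in X$ we have $\rho(z,z')=\delta(z,z')/\Pr[z\text{ or }z']$. Hence $\min(x_z,x_{z'})\,\rho(z,z')\le\delta(z,z')$. Multiply by $c_e$, sum, and use (6). ∎

Given a partition of $X$, call a point *alone* if its part contains no other point of its cloud. The framework needs only the following guarantee, which is proved in Section 5.

**Theorem 4.2.** *The inner procedure samples a partition of $X$ such that:*

1. *every point is alone with probability at least $3/4$;*
2. *the expected $\hat c$-weight of the separated pairs is $O(\log^{2/3}n)\,\hat c[\rho]$.*

We turn such partitions into a labeling as in [11].

> **Algorithm 2: rounding.** Repeat the following independently until every vertex has a label.
>
> 1. Sample a partition by the inner procedure. Add empty parts until there are $N$ parts, and choose one part $P$ uniformly.
> 2. Choose $\theta\in(0,1]$ uniformly, and let $Q=\{z\in P:x_z\ge\theta\}$.
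> 3. Say that $u$ is *decided* in this round if $Q\cap X_u$ consists of a single point $(u,a)$. If $u$ is decided and has no label yet, give it the label $a$.

### 4.2. Analysis

**Lemma 4.3.** *Algorithm 2 uses $O(N\log n)$ rounds in expectation. Its output has expected cost $O(\log^{2/3}n)\cdot\mathrm{val}$.*

*Proof.* A vertex $u$ is decided if some $z\in X_u$ is alone, the part of $z$ is chosen, and $\theta\le x_z$. These events are disjoint for different $z$. So in every round
$$\Pr[u\text{ is decided}]\ge\sum_{z\in X_u}\frac34\cdot\frac{x_z}N=\frac3{4N}.$$
This gives the bound on the number of rounds.

Say that a round *breaks* $e=(u,v)$ if $Q$ contains an unmatched label of $u$ or $v$, or exactly one point of a pair matched by $M_e$. The probability of this is at most
$$\frac1N\Bigg(\sum_{z\text{ unmatched}}x_z+\sum_{z,z'\text{ matched}}\Big(|x_z-x_{z'}|+2\min(x_z,x_{z'})\Pr[z,z'\text{ separated}]\Big)\Bigg).$$

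In a round that does not break $e$, the matching $M_e$ is a bijection between $Q\cap X_u$ and $Q\cap X_v$. Consider the first round in which $u$ or $v$ is decided. Unless that round breaks $e$, both vertices receive their labels in it, and $e$ is satisfied. Therefore
$$\Pr[\text{the output violates }e]\le\frac{\Pr[\text{a round breaks }e]}{3/(4N)}.$$

Multiply by $c_e$ and sum over $e$. Using $|x_z-x_{z'}|\le\delta(z,z')$, equation (6) and Theorem 4.2, we bound the expected cost by
$$\tfrac43\big(2\,\mathrm{val}+O(\log^{2/3}n)\,\hat c[\rho]\big).$$
Lemma 4.1(3) completes the proof. ∎

## 5. The inner procedure

The procedure has two phases. The first uses the diffusion to produce parts that contain fewer than $K$ points of each cloud. The second splits each part by orthogonal separators. A part from the first phase has at most $nK$ points, and this is why $q$ does not enter the ratio.

Set
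$$K=2^{\lceil\log^{1/3}n\rceil+2},\qquad m=1+\Big\lceil\frac{\log(nK)}{\log(K/2)}\Big\rceil=O(\log^{2/3}n).$$

> **Algorithm 3: inner procedure.**
>
> 1. On every set of at most $r$ points, take the common refinement of $m$ independent samples of the local partition. Apply Theorem 3.1 to the resulting local partition, with weights $\hat c$, to obtain distributions $p_z$.
> 2. Let $g(z,w)=\min\{1,\max\{0,\,KJ(z,w)-1\}\}$, and let $\tilde p_z(w)=p_z(w)\,g(z,w)$.
> 3. Draw independent uniform pairs $(w,\theta)\in X\times(0,1]$. Assign each $z$ to the point $w$ of the first pair with $\theta\le\tilde p_z(w)$. Let $P_w$ be the set of points assigned to $w$.
> 4. For each nonempty $P_w$, draw independent sets from Fact 2.3, using the vectors of Lemma 4.1(2), $s=nK$ and $k=4K$. Put each point of $P_w$ in the first set that contains it. Output the resulting parts.

Steps 1 and 2 are deterministic and are carried out only once. Here and below, $J$ and $\rho$ refer to the local partition before refinement.

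### 5.1. Details and analysis of the inner procedure

In the refined local partition, $z$ and $w$ share a class with probability $J(z,w)^m$. Moreover $1-J^m\le m\rho$. Theorem 3.1 therefore gives
$$p_z(w)\le J(z,w)^m,\qquad \sum_{\{z,z'\}}\hat c(z,z')\|p_z-p_{z'}\|_1\le3m\,\hat c[\rho].\tag{7}$$

We first show that the truncation in Step 2 changes little.

**Lemma 5.1.** *For all $z,z'\in X$, we have $\|\tilde p_z\|_1\ge1/2$ and*
$$\|\tilde p_z-\tilde p_{z'}\|_1\le\|p_z-p_{z'}\|_1+2\rho(z,z').$$

*Proof.* Let $L_z=\{w:J(z,w)<2/K\}$. Summing Lemma 4.1(1) over the clouds gives $\sum_wJ(z,w)\le n$. By (7) and the choice of $m$,
$$p_z(L_z)\le(2/K)^{m-1}\,n\le1/K.$$
Outside $L_z$ we have $g(z,w)=1$. This proves the first claim.

For every $w$,
$$|\tilde p_z(w)-\tilde p_{z'}(w)|\le|p_z(w)-p_{z'}(w)|+\min\{p_z(w),p_{z'}(w)\}\,|g(z,w)-g(z',w)|.$$
The last factor vanishes outside $L_z\cup L_{z'}$. It is always at most $K\rho(z,z')$, by the triangle inequality for $\rho$. The minima sum to at most $2/K$ over $L_z\cup L_{z'}$. This proves the second claim. ∎

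**Lemma 5.2.** *Every set $P_w$ contains fewer than $K$ points of each cloud. The expected $\hat c$-weight of the pairs separated in Step 3 is at most $(6m+4)\,\hat c[\rho]$.*

*Proof.* If $z\in P_w$, then $g(z,w)>0$, and so $J(z,w)>1/K$. The first claim follows from Lemma 4.1(1).

Consider the first pair $(w,\theta)$ that is accepted by $z$ or by $z'$. If both accept it, they are not separated. So they are separated with probability at most
$$\frac{\|\tilde p_z-\tilde p_{z'}\|_1}{\sum_w\max\{\tilde p_z(w),\tilde p_{z'}(w)\}}\le2\|\tilde p_z-\tilde p_{z'}\|_1.$$
Now apply Lemma 5.1 and (7). ∎

*Proof of Theorem 4.2.* Condition on the outcome of Step 3, and fix a set $P_w$. It has at most $nK$ points. Their vectors have nonnegative inner products and squared distances $2\rho$, so Fact 2.3 applies.

Two points $z,z'\in P_w$ end in the same part exactly when the first set that contains one of them contains both. A set contains at least one of them with probability at least $\beta$.

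If $z$ and $z'$ are distinct points of one cloud, their vectors are orthogonal. They therefore stay together with probability at most $1/(4K)$. By Lemma 5.2 and a union bound, every point is alone with probability at least $3/4$.

An arbitrary pair $z,z'\in P_w$ is separated in Step 4 with probability $O(\sqrt{\log(nK)\log K})\,\rho(z,z')$. Together with Lemma 5.2, this bounds the expected separated weight by
$$O\big(m+\sqrt{\log(nK)\log K}\big)\,\hat c[\rho]=O(\log^{2/3}n)\,\hat c[\rho].\qquad∎$$

## 6. Arbitrary groups

We reduce group feedback edge set to a unique game whose alphabet has quasi-polynomial size. The *gain* of a walk is the product of the elements $\gamma_e$ along it, with inverses for edges traversed backwards. We begin with a crude solution. The argument is standard, and we include it for completeness.

**Lemma 6.1.** *A labeling of cost $O(\log n)\cdot\mathrm{OPT}$ can be found in expected polynomial time.*

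*Proof.* Minimize $\sum_ec_ed_e$ over lengths $d\ge0$ under which every closed walk with nonidentity gain has length at least 1. The indicator vector of the edges violated by a labeling is feasible, so the minimum is at most $\mathrm{OPT}$.

The constraints can be separated as follows. For each root $s$, label the vertices of its component by the gains of their paths in a shortest-path tree. A closed walk through $s$ with nonidentity gain contains an edge violated by this labeling. That edge and the two tree paths to its ends form a closed walk that has nonidentity gain and is no longer. So it suffices to inspect $n|E|$ closed walks, and the ellipsoid method solves the program.

Apply Fact 2.2 with radius $1/4$. Label each vertex by the gain of a shortest path from the center of its part. An uncut edge with $d_e<1/2$ closes a walk of length less than 1, and hence is satisfied. The expected cost is thus $O(\log n)\sum_ec_ed_e$. Repeat until the cost is at most twice this bound. ∎

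Let $\ell_0$ be this labeling, and let $F_0$ be the set of edges it violates. For each $e=(u,v)$, replace $\gamma_e$ by $\ell_0(u)\gamma_e\ell_0(v)^{-1}$. A labeling $\ell$ of the new instance has the same cost as the labeling $v\mapsto\ell(v)\ell_0(v)$ of the old one. So we may assume that $\gamma_e=1$ for all $e\notin F_0$.

**Lemma 6.2.** *For some $R=O(\log^2n)$, there is a labeling of cost at most $2\,\mathrm{OPT}$ in which every label is a product of at most $R$ of the elements $\gamma_e^{\pm1}$.*

*Proof.* Let $\ell^*$ be an optimal labeling, and consider the graph of the edges it satisfies. Give length 1 to the edges of $F_0$ and length 0 to all others. Apply Fact 2.2 with radius $R$. The expected weight of the cut edges is $O(\log n)\,c(F_0)/R$. This is at most $\mathrm{OPT}$ when $R$ is a large enough constant times $\log^2n$. Fix a partition that cuts weight at most $\mathrm{OPT}$.

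On a part with center $s$, define $\ell(v)=\ell^*(s)^{-1}\ell^*(v)$. Every uncut edge satisfied by $\ell^*$ remains satisfied. The label $\ell(v)$ is the gain of a path of length at most $R$ from $s$ to $v$. Such a path has at most $R$ edges with $\gamma_e\ne1$. ∎

## 7. Running time analysis

*Proof of Theorem 1.1.* We can test whether $\mathrm{OPT}=0$ by trying every label at one vertex of each component and propagating along the edges. So assume $\mathrm{OPT}\ge1$.

The relaxation has $N^{O(r)}$ variables and constraints. The uniform distribution on labelings lies in the relative interior of its feasible region. Standard semidefinite programming therefore finds a feasible solution with $\mathrm{val}\le\mathrm{OPT}+1\le2\,\mathrm{OPT}$, in time polynomial in the size of the program.

The local partition is explicit. Let $S$ be the set of points that hold in one sampled labeling. The classes $A_1,\dots,A_j$ appear in this order with probability
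$$\prod_{i=1}^j\frac{\Pr[S\cap R_i=A_i]}{\Pr[S\cap R_i\ne\emptyset]},\qquad R_i=A_i\cup\dots\cup A_j.$$
The common refinement is computed by $m-1$ convolutions over pairs of partitions. These computations, together with Theorem 3.1, take $N^{O(r)}$ operations.

After that, each call of the inner procedure takes expected time polynomial in $N$, and Algorithm 2 makes $O(N\log n)$ calls in expectation. Since $r=O(\log^4N)$, the running time is as stated. The bound on the cost is Lemma 4.3. ∎

*Proof of Theorem 1.2.* Normalize the instance as in Section 6. Let $\Sigma$ be the set of all products allowed by Lemma 6.2, so that
$$q=|\Sigma|\le(2|E|+1)^{O(\log^2n)}.$$
For each edge $e$, let $M_e$ consist of the pairs $(a,a\gamma_e)$ with both entries in $\Sigma$. This defines a unique game on the same $n$ vertices. Each of its labelings has the same cost in the group instance, and its optimum is at most $2\,\mathrm{OPT}$.

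Theorem 1.1 gives a labeling of expected cost $O(\log^{2/3}n)\cdot\mathrm{OPT}$. Since $\log(nq)$ is polylogarithmic in $n+|E|$, the running time is quasi-polynomial. ∎
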